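\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\tq}{\tilde q}
\newcommand{\tp}{\tilde p}
\newcommand{\tu}{\tilde u}
\newcommand{\te}{\tilde e}
\newcommand{\tga}{\tilde\gamma}

\title[The $N$-body problem with $L^1_{loc}$ central forces]{On the $N$-body Liouville equation with $L^1_{loc}$ central forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any number of particles, in any dimension, interact through central pair forces which are only locally integrable. We prove that Newton's equations have a unique maximal a.e.\ flow, and that bounded solutions of the Liouville equation are renormalized. Under the usual conditions excluding blow-up, the flow is global and stable and the Liouville equation is well posed. If the forces are continuous, almost every initial condition has only one classical solution. The same results hold for a class of many-body potentials.
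\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Liouville equation
\begin{equation}\label{liou}
\partial_t f+p\cdot\nabla_q f+F(q)\cdot\nabla_p f=0,\qquad f(0,\cdot)=f^o,
\end{equation}
together with Newton's equations
\begin{equation}\label{ode}
\dot q=p,\qquad \dot p=F(q).
\end{equation}
Here $z=(q,p)$ belongs to $\Omega=Q\times\RR^n$, with $Q$ open in $\RR^n$, and $F=-\nabla U$ belongs to $L^1_{loc}(Q)$. We write $b(z)=(p,F(q))$. The main example is that of $N$ particles in $\RR^d$, with
\begin{equation}\label{pair}
U=\sum_{i<j}V_{ij}(|x_i-x_j|).
\end{equation}
We shall show that in this example the flow is unique as soon as the equations make sense, that is, as soon as the $V_{ij}'$ are locally integrable.

We first fix the vocabulary. Given a Borel representative of $F$, a solution of \eqref{ode} is a locally absolutely continuous curve $\ga=(q,p)$ in $\Omega$ which satisfies the equations at almost every time.

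\begin{defn}
A function $f\in L^\infty([0,\infty)\times\Omega)$ is a solution of \eqref{liou} if
$$\int f\,(\partial_t\varphi+b\cdot\nabla\varphi)\,dt\,dz=-\int f^o\varphi(0,\cdot)\,dz\qquad\text{for all }\varphi\in C_c^\infty([0,\infty)\times\Omega).$$
A measurable $f$ is a renormalized solution if $\omega(f)$ is a solution with datum $\omega(f^o)$ for every bounded $\omega\in C^1(\RR)$.
\end{defn}

\begin{defn}
A generalized flow is a finite Borel measure $\eta$ on the set of solutions $\ga:[t_\ga^-,t_\ga^+]\to\Omega$ of \eqref{ode}, where $t_\ga^-<t_\ga^+$ range in a bounded interval, such that for some constant $C_\eta$ and all Borel $\varphi\ge0$
\begin{equation}\label{comp}
\int\!\!\int_{t_\ga^-}^{t_\ga^+}\varphi(t,\ga(t))\,dt\,d\eta(\ga)\le C_\eta\int\varphi\,dt\,dz .
\end{equation}
\end{defn}

The trajectories of an a.e.\ flow \cite{DPL} or of a regular Lagrangian flow \cite{Amb}, issued from a set of finite measure, form a generalized flow. Other examples come from the following consequence of Smirnov's decomposition theorem \cite{Smi}; see \cite{BB} for this formulation. It is the only result from the theory of rough flows that we use.

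\begin{prop}\label{smirnov}
Let $\theta\ge0$ be bounded, with compact support in $\RR\times\Omega$, and assume that $\mathfrak m=\partial_t\theta+\operatorname{div}(b\theta)$ is a finite measure. Then there is a generalized flow $\eta$ for which the left hand side of \eqref{comp} equals $\int\varphi\theta$, and under which the initial point $(t^-_\ga,\ga(t^-_\ga))$ has law $\mathfrak m^+$ and the final point $(t^+_\ga,\ga(t^+_\ga))$ has law $\mathfrak m^-$.
\end{prop}

Two kinds of uniqueness results are known for \eqref{liou}--\eqref{ode}. Those of the first kind hold in all dimensions and ask for derivatives of the force. DiPerna and Lions \cite{DPL} treat $F\in W^{1,1}_{loc}$, Bouchut \cite{Bou} and Ambrosio \cite{Amb} treat $F\in BV_{loc}$, and Champagnat and Jabin \cite{CJ} treat $F\in H^{3/4}\cap L^\infty$. For $N$ particles, Hauray \cite{Hau2} allows pair forces which are locally $BV$ outside the origin.

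Those of the second kind ask for no derivative, but they need a two-dimensional phase space, where the energy can serve as a coordinate. They are due to Bouchut and Desvillettes \cite{BD}, Hauray \cite{Hau1}, Alberti, Bianchini and Crippa \cite{ABC}, and Gusev and Korobkov \cite{GK}. In particular \cite[Theorem 2]{Hau1} settles the case of one particle on a line with $F\in L^1_{loc}$, and therefore of two particles on a line. The method depends on the integrability of the system, which is lost for three particles.

For many particles and forces without derivatives we know of no uniqueness result, even when the forces are continuous. Jabin and Wang \cite[Section 1.1]{JW} consider renormalized solutions or a well posed flow to be ``out of reach'' for merely bounded pair forces. The mean-field limits of \cite{JW,BDJ} are for this reason formulated for weak solutions which may not be unique.

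We solve this problem for central forces, for all $N$ and $d$, under the assumption $V_{ij}'\in L^1_{loc}$ used in \cite{Hau1} for two particles on a line (Theorem \ref{thN}). It is a special case of Theorems \ref{thloc} and \ref{thglob}, stated in Section 2. The proof compares two trajectories through a corrected difference of velocities. In the derivative of this quantity the differences of rough forces cancel. What remains is controlled by products of two \emph{distinct} forces, and such products are integrable because their factors depend on independent variables.

Several ideas come from earlier work. The correction is modelled on the energy coordinate of \cite{BD,Hau1}. That transversality can replace continuity in uniqueness theorems is known from the work of Bressan and Shen \cite{Bre,BS}. Maximal functions were used to estimate rough flows by Crippa and De Lellis \cite{CDL}. Lemma \ref{sard} is a flux argument in the spirit of Aizenman \cite{Aiz}, and Section 4.2 follows the principle of Nagumo's criterion \cite{Nag}. The passage from generalized flows to a maximal flow is in the spirit of \cite{Amb,ACF}.

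\section{Main result}

We consider potentials of the form
\begin{equation}\label{struct}
U(q)=\Phi\big(q,V_1(\phi_1(q)),\dots,V_m(\phi_m(q))\big)
\end{equation}
under the following hypotheses, in which $\EE$ is a finite-dimensional Euclidean space.
\begin{itemize}
\item[(H1)] $\phi_\al\in C^2(Q)$. At each point of $Q$ the gradients $\nu_\al=\nabla\phi_\al$ are nonzero and no two of them are parallel.
\item[(H2)] $V_\al\in W^{1,1}_{loc}(\phi_\al(Q);\EE)$ and $\Phi\in C^2(Q\times\EE^m)$.
\end{itemize}
The number $m$ may be much larger than $n$. We fix Borel representatives of the $V_\al'$, continuous ones when possible, and we define $F$ everywhere by the chain rule. Set
$$r_\al=\phi_\al(q),\qquad u_\al=\nu_\al(q)\cdot p,\qquad A_\al=\nu_\al(q)\cdot F(q)+D^2\phi_\al(q)(p,p).$$
Along a solution, $\dot r_\al=u_\al$ and $\dot u_\al=A_\al$. A point of $\Omega$ is called \emph{critical} if some $u_\al$ vanishes there.

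\begin{defn}
A solution of \eqref{ode} is regular if, for each $\al$,
\begin{itemize}
\item[a.] $t\mapsto V_\al'(r_\al(t))$ is locally integrable;
\item[b.] at each of its zeros, $t\mapsto u_\al(t)$ has a nonzero derivative.
\end{itemize}
\end{defn}

By \eqref{comp}, condition a holds for almost every curve of a generalized flow. It implies that $V_\al(r_\al(t))$ is locally absolutely continuous with derivative $V_\al'(r_\al)u_\al$, as one sees by truncating $V_\al'$. Hence it implies that the energy $|p|^2/2+U(q)$ is conserved.

\begin{thm}\label{thloc}
Assume (H1)--(H2). There is a set $\Omega_*\subset\Omega$ of full measure with the following properties.
\begin{itemize}
\item[i.] For $z\in\Omega_*$ there is a regular solution $X_t(z)$, $T_-(z)<t<T_+(z)$, with $X_0(z)=z$, of which every regular solution equal to $z$ at time $0$ is a restriction. We call it the orbit of $z$. It stays in $\Omega_*$, and near a finite end of its interval it is not contained in any compact subset of $\Omega$.
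\item[ii.] If the $V_\al$ are $C^1$, every solution equal to $z\in\Omega_*$ at time $0$ is a restriction of the orbit of $z$.
\item[iii.] The map $X_t$ preserves Lebesgue measure from its domain onto its range, and $X_t\circ X_s=X_{t+s}$ wherever the left hand side is defined. Almost every curve of any generalized flow is an arc of an orbit.
\item[iv.] Every bounded solution of \eqref{liou} is renormalized, and $f(t,X_t(z))=f^o(z)$ for almost all $(t,z)$ with $0<t<T_+(z)$.
\end{itemize}
\end{thm}

\begin{thm}\label{thglob}
Assume in addition that $U\ge-C(1+|q|^2)$ and that the set
$$\Sigma=\{q\in\partial Q:\ \liminf_{q'\to q}U(q')<+\infty\}$$
satisfies $\mathcal H^{n-1}(\Sigma)=0$. Then $T_\pm=\pm\infty$ almost everywhere. For every measurable $f^o$, the function $f^o\circ X_{-t}$ is the unique renormalized solution of \eqref{liou}, and the unique bounded solution if $f^o$ is bounded. If potentials $U_k\in C^2(\RR^n)$ have complete flows $X^k$ and $\nabla U_k\to\nabla U$ in $L^1_{loc}(Q)$, then $X^k_t\to X_t$ locally in measure on $\Omega$ for every $t$.
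\end{thm}

\textbf{Remarks}
\begin{itemize}
\item[i.] By Theorem \ref{thloc}.iii, every a.e.\ flow or regular Lagrangian flow coincides with $X$. Regularity of the trajectories is thus a conclusion, and it tells which solution the flow selects.
\item[ii.] The approximations $U_k$ need not have the form \eqref{struct}.
\item[iii.] We do not know whether Theorem \ref{thloc}.ii remains true for discontinuous forces. Nothing is claimed for arbitrary non-central forces.
\end{itemize}

Call a regular solution on an open interval \emph{rigid} if any regular solution which agrees with it at one time agrees with it on their common interval. When the $V_\al$ are $C^1$, we require this of any solution, regular or not. The core of the paper is the next statement.

\begin{prop}\label{rigid}
Under (H1)--(H2), almost every curve $\ga$ of a generalized flow is regular and rigid on $(t_\ga^-,t_\ga^+)$.
\end{prop}

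Section 3 contains the estimates away from critical points, with their dependence on the size of the $u_\al$. In Section 4 we use them to cross critical points and prove Proposition \ref{rigid}. The two theorems are deduced in Section 5.

\section{Transversal motion}

\subsection{Localization}
Fix $q_*\in Q$, $R\ge1$ and a small $\rho_*>0$. Put $B_k=B(q_*,k\rho_*)$, with $\overline{B_3}\subset Q$, and
$$D=B_1\times B(0,R),\qquad D'=B_2\times B(0,2R).$$
By (H1) we may take $\rho_*$ so small that each pair $(\phi_\al,\phi_\be)$, $\al\ne\be$, can be completed by $n-2$ linear functions to a bi-Lipschitz chart of $B_3$. Countably many such sets $D$ cover $\Omega$. After rescaling the $\phi_\al$, and modifying the $V_\al$ outside $\phi_\al(\overline{B_3})$, we may assume that $|\nu_\al|\le1$ on $B_3$ and that $V_\al\in W^{1,1}(\RR)$ has compact support.

A \emph{splitting} is a decomposition $V_\al=\bar V_\al+W_\al$ with $\bar V_\al\in C_c^\infty$ and $\|W_\al\|_{W^{1,1}}\le1$. The constants $C$, $C_1$, $\eps_0$ and those in $O(\cdot)$ may depend on the data above, but never on the splitting. We set
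$$g_\al=|W_\al'|,\qquad y_\al(q)=W_\al(\phi_\al(q)),\qquad \Psi(q,y)=\Phi\big(q,(\bar V_\al(\phi_\al(q))+y_\al)_\al\big).$$
Then $U(q)=\Psi(q,y(q))$ and
$$F=F_0+\sum_\al e_\al\nu_\al,\qquad F_0=-(\nabla_q\Psi)(q,y(q)),\qquad e_\al=-\nabla_{y_\al}\Psi(q,y(q))\cdot W_\al'(r_\al).$$
For $q\in B_3$ and $|y_\al|\le 1$, the first and second derivatives of $\Psi$ in $y$ are bounded by $C$. In particular $|e_\al|\le Cg_\al(r_\al)$. Let $L\ge1$ be a bound for the whole Hessian of $\Psi$ on the same set; it does depend on the splitting. The field $F_0$ is continuous.

Finally, let
$$h(q)=\sum_{\al\ne\be}g_\al(\phi_\al(q))\,g_\be(\phi_\be(q)),\qquad \|h\|=\|h\|_{L^1(B_3)}.$$
In the charts, Fubini's theorem gives
\begin{equation}\label{hnorm}
\|h\|\le C\sum_{\al\neq\be}\|g_\al\|_{L^1}\|g_\be\|_{L^1}.
\end{equation}
The image of a ball under a chart contains a cube of comparable size. So there is also a constant $C_1\ge24$ such that, for $q\in B_1$, $C_1\rho\le\rho_*$ and $\al\ne\be$,
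\begin{equation}\label{chart}
\int_{|v-\phi_\al(q)|\le5\rho}g_\al(v)\,dv\int_{|v-\phi_\be(q)|\le5\rho}g_\be(v)\,dv\le C\rho^{2-n}\int_{B(q,C_1\rho)}h .
\end{equation}

\subsection{A corrected difference of velocities}
Let $\eps_0$ be a small constant, to be decreased finitely many times, and let $0<\eps\le\eps_0$. Consider a solution $\ga=(q,p)$ with values in $D$ on an interval $I=[t_I,t_I+\ell]$, and put
$$\ka_\al=|u_\al(t_I)|,\qquad J_\al=\{v:\ |v-r_\al(t_I)|\le3\ka_\al\ell\}.$$

\begin{defn}
Let $\ka\in2^{\mathbb Z}$. The solution $\ga$ is transversal on $I$ with speed $\ka$ if $\ka\le\min_\al\ka_\al<2\ka$ and
\begin{itemize}
\item[(T1)] $L\ell\le\eps$, and $\ell\,(1+|F_0|)\le\eps_0\ka$ on the closed ball $\overline B(q(t_I),2R\ell)$;
\item[(T2)] $\int_{J_\al}g_\al\le\eps\ka\ka_\al$ for all $\al$.
\end{itemize}
\end{defn}

Assume this. Note that $\ka\le\ka_\al\le R$, $\ell\le\eps_0$ and $\ell\le\eps_0\ka$. As long as $|u_\al(t)-u_\al(t_I)|\le\ka/2$ for all $\al$, each $r_\al$ moves monotonically in $J_\al$, so that $\int g_\al(r_\al)\,dt\le2\eps\ka$. Then $p$ and the $u_\al$ vary by at most $C\eps_0\ka\le\ka/8$. By continuity this is true on all of $I$.

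We say that $(\tq,\tp)$ is \emph{near} $\ga$ at time $t\in I$ if $|\tq-q(t)|\le\ka\ell$ and $|\tp-p(t)|\le\ka/4$. Quantities evaluated at this point carry a tilde, and the others are evaluated at $\ga(t)$. Such a point lies in $D'$, $\tq$ lies in the ball of (T1), and
\begin{equation}\label{near}
|\tu_\al-u_\al(t_I)|\le\ka/2,\qquad \tilde r_\al\in J_\al,\qquad \ka_\al\le|u_\al+\tu_\al|\le3\ka_\al .
\end{equation}
Let $y^\al$ be the vector $y=y(q)$ with its component $y_\al$ replaced by $\tilde y_\al$. We define $\xi=\tq-q$ and
\begin{equation}\label{defw}
\Delta_\al=\Psi(q,y)-\Psi(q,y^\al),\qquad \lambda_\al=\frac{2\Delta_\al}{u_\al+\tu_\al},\qquad w=\tp-p-\sum_\al\lambda_\al\nu_\al .
\end{equation}
For one particle on a line with $U=W(q)$, the quantity $w$ is the difference of the two energies divided by the mean velocity. In general there is no conserved energy attached to the index $\al$, but $w$ will still be almost constant. By (T2) and \eqref{near},
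\begin{equation}\label{mu}
\mu_\al:=\frac1{\ka_\al}\Big|\int_{r_\al}^{\tilde r_\al}g_\al\Big|\le\eps\ka,\qquad |\tilde y_\al-y_\al|\le\ka_\al\mu_\al,\qquad|\lambda_\al|\le C\mu_\al .
\end{equation}

For $0<\rho\le\ka\ell/8$, the \emph{tube} $\TT(\ga,\rho)$ is the set of $(t,\tq,\tp)$ such that $(\tq,\tp)$ is near $\ga$ at time $t\in I$ and $|\xi|+\ell|w|<\rho$. On it, $|\tp-p|\le\ka/8+C\eps\ka\le\ka/6$. Hence the tube is a relatively open neighbourhood of the graph of $\ga$ in $I\times D'$. For $0<\rho\le\ka\ell$ we also put
$$K_\ga(\rho)=\rho^{-n}\int_I\int_{B(q(t),\rho)}h(q')\,dq'\,dt .$$
This is continuous in $(\ga,\rho)$.

\begin{lemma}\label{fill}
If $16\rho\le\ka\ell$, then $\rho^{2n}\ell^{-n}K_\ga(\rho)\le C\int_{\TT(\ga,2\rho)}h(\tq)\,dt\,d\tq\,d\tp$.
\end{lemma}

\begin{proof}
Fix $t$ and $\tq$ with $|\xi|<\rho$. By \eqref{near} and \eqref{mu}, the map $\tp\mapsto p+\sum\lambda_\al\nu_\al$ sends $\overline B(p,\ka/4)$ into $B(p,C\eps\ka)$, with Lipschitz constant at most $C\eps\le1/2$. If $p_*$ is its fixed point, then $|w|\le\frac32|\tp-p_*|$. So the tube contains $(t,\tq,\tp)$ whenever $|\tp-p_*|<\rho/(2\ell)$.
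\end{proof}

\begin{lemma}\label{stab}
Let $\ga$ be transversal on $I$. Assume that $0<C_1\rho\le\ka\ell$ and $K_\ga(C_1\rho)\le\eps\ka^2/\ell$. Let $\tga$ be any solution on an interval $I'\subset I$ with $(s,\tga(s))\in\TT(\ga,\rho)$ for some $s$. Then the graph of $\tga$ lies in $\TT(\ga,3\rho)$, we have $\int_{I'}|\tp-p|\,dt\le4\rho$, and for $t\in I'$
\begin{equation}\label{affine}
\ell\,|w(t)-w(s)|+|\xi(t)-\xi(s)-(t-s)w(s)|\le C\eps\rho .
\end{equation}
\end{lemma}

\begin{proof}
We work on the largest interval $I''\subset I'$ containing $s$ on which the graph of $\tga$ lies in $\TT(\ga,3\rho)$. There $r_\al$ and $\tilde r_\al$ are monotone $C^1$ functions with speed between $\ka_\al/2$ and $3\ka_\al/2$, so the quantities \eqref{defw} are absolutely continuous.

\textbf{Step 1.} The cancellation.

Let $G_\al=g_\al(r_\al)+g_\al(\tilde r_\al)$ and
$$\Err=\sum_\al\Big[\frac{G_\al}{\ka}\Big(|w|+\frac{|\xi|}{\ell}\Big)+\frac{\mu_\al}{\ell}\Big]+\sum_{\al\ne\be}\frac{G_\al\mu_\be}{\min(\ka_\al,\ka_\be)} .$$
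The important point is that $\Err$ contains no product $G_\al\mu_\al$. We claim that
\begin{align}
\dot\Delta_\al&=\te_\al\tu_\al-e_\al u_\al+O(\ka_\al\Err),\label{c1}\\
(e_\al+\te_\al)(\tu_\al-u_\al)&=(e_\al+\te_\al)|\nu_\al|^2\lambda_\al+O(\ka_\al\Err),\label{c2}\\
\lambda_\al\tfrac{d}{dt}(u_\al+\tu_\al)&=(e_\al+\te_\al)|\nu_\al|^2\lambda_\al+O(\ka_\al\Err).\label{c3}
\end{align}

In $\dot\Delta_\al$, the variations of $q$ and of the $y_\be$, $\be\ne\al$, contribute $O(\ka_\al\mu_\al(L+\sum_{\be\ne\al}G_\be))$. The variation of $y_\al$ contributes $-e_\al u_\al$. That of $\tilde y_\al$ contributes
$$-\nabla_{y_\al}\Psi(q,y^\al)\cdot W_\al'(\tilde r_\al)\tu_\al=\te_\al\tu_\al+O\Big(\ka_\al G_\al\Big(L|\xi|+\sum_{\be\ne\al}\mu_\be\Big)\Big).$$
Since $L\le1/\ell$ and $\ka\le\ka_\al\le R$, this gives \eqref{c1}. Next, the definition of $w$ yields
$$\tu_\al-u_\al=|\nu_\al|^2\lambda_\al+O\Big(|w|+|\xi|+\sum_{\be\ne\al}\mu_\be\Big),$$
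whence \eqref{c2}. Finally $1+|F_0|\le\ka/\ell$ at both points, by (T1). So
$$\tfrac{d}{dt}(u_\al+\tu_\al)=A_\al+\tilde A_\al=|\nu_\al|^2(e_\al+\te_\al)+O\Big(\frac\ka\ell+G_\al|\xi|+\sum_{\be\ne\al}G_\be\Big),$$
whence \eqref{c3}.

Now use the identity $2(\te\tu-eu)=(\te-e)(u+\tu)+(e+\te)(\tu-u)$. The main terms of \eqref{c2} and \eqref{c3} cancel, and
$$(u_\al+\tu_\al)\dot\lambda_\al=2\dot\Delta_\al-\lambda_\al\tfrac{d}{dt}(u_\al+\tu_\al)=(\te_\al-e_\al)(u_\al+\tu_\al)+O(\ka_\al\Err).$$
Thus $\dot\lambda_\al=\te_\al-e_\al+O(\Err)$. We insert this in
$$\dot w=F_0(\tq)-F_0(q)+\sum_\al\big[(\te_\al-e_\al-\dot\lambda_\al)\nu_\al+\te_\al(\tilde\nu_\al-\nu_\al)-\lambda_\al\dot\nu_\al\big].$$
As $|F_0(\tq)-F_0(q)|\le L(|\xi|+\sum\ka_\al\mu_\al)$, we obtain
\begin{equation}\label{wdot}
|\dot w|\le L|\xi|+C\Err .
\end{equation}

\textbf{Step 2.} Integration of the error.

On $I''$ we have $|\xi|\le3\rho$ and $|w|\le3\rho/\ell$. By (T1), $\int L|\xi|\,dt\le3\eps\rho$. By (T2), $\int G_\al\,dt\le4\eps\ka$. Since $|\tilde r_\al-r_\al|\le3\rho$,
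\begin{equation}\label{intmu}
\int\mu_\al\,dt\le\frac1{\ka_\al}\int_{J_\al}g_\al(v)\,\big|\{t\in I:|r_\al(t)-v|\le3\rho\}\big|\,dv\le12\eps\rho .
\end{equation}

There remain the products. For $\al\ne\be$, let $E$ be the set of $(v,v')$ such that $|v-r_\al(t)|\le3\rho$ and $|v'-r_\be(t)|\le3\rho$ for some $t\in I$. The changes of variable $v=r_\al(t)$ and $v=\tilde r_\al(t)$ give
$$\int G_\al\mu_\be\,dt\le\frac4{\ka_\al\ka_\be}\iint_Eg_\al(v)g_\be(v')\,dv\,dv' .$$
If $(v,v')\in E$, the two inequalities defining $E$ hold with $5\rho$ in place of $3\rho$ on a subinterval of $I$ of length $\rho/\max(\ka_\al,\ka_\be)$. Integrating \eqref{chart} along $q(t)$, we deduce
$$\iint_Eg_\al(v)g_\be(v')\,dv\,dv'\le C\max(\ka_\al,\ka_\be)\,\rho\,K_\ga(C_1\rho).$$
Therefore
$$\int\frac{G_\al\mu_\be}{\min(\ka_\al,\ka_\be)}\,dt\le\frac{C\rho K_\ga(C_1\rho)}{\min(\ka_\al,\ka_\be)^2}\le\frac{C\eps\rho}{\ell}.$$

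By \eqref{wdot}, $\int_{I''}|\dot w|\le C\eps\rho/\ell$. Since $\dot\xi=\tp-p=w+\sum\lambda_\al\nu_\al$, this and \eqref{intmu} give \eqref{affine} and $\int|\tp-p|\le3\rho+C\eps\rho\le 4\rho$ on $I''$. It follows that $|\xi|+\ell|w|\le2\rho+C\eps\rho\le5\rho/2$ on $I''$. So $I''$ is open and closed in $I'$, and $I''=I'$.
\end{proof}

\subsection{A maximal inequality}
The distance between two solutions is not known in advance, so we need Lemma \ref{stab} for all radii at once. If $\ga$ is transversal on $I$ with speed $\ka$, we say that $I$ is \emph{good} for $\ga$ when
$$K_\ga(\rho)<\eps\ka^2/\ell\qquad\text{for all }0<\rho\le\ka\ell,$$
and that it is \emph{bad} otherwise. The Hardy--Littlewood maximal function of $h$ need not be integrable, so we cannot use it to estimate $\sup_\rho K_\ga$. We apply instead Vitali's argument to the tubes themselves.

\begin{lemma}\label{maximal}
For every generalized flow $\eta$, every $I$ of length $\ell$ and every $\ka$,
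$$\eta\{\ga:\ I\text{ is bad for }\ga,\text{ with speed }\ka\}\le C\,C_\eta\,\frac{\ell^2}{\eps\ka}\,\|h\| .$$
\end{lemma}

\begin{proof}
Put $\Lambda=\eps\ka^2/\ell$. The bound to be proved is $CC_\eta\ell\ka\|h\|/\Lambda$. By \eqref{near}, the curves under consideration and their tubes lie in $I\times D'_\ka$, where $D'_\ka=D'\cap\{\min_\al|u_\al|\le3\ka\}$. For fixed $q$, the section of $D'_\ka$ has measure at most $C\ka$.

By \eqref{comp}, the integral of $K_\ga(\ka\ell)$ over these curves is at most $CC_\eta\ell\ka\|h\|$. Markov's inequality thus takes care of those with $K_\ga(\ka\ell)\ge(2C_1)^{-n}\Lambda$.

Let $\Gamma$ be the set of the remaining ones. For $\ga\in\Gamma$, let $\rho_\ga$ be the largest $\rho\le\ka\ell$ with $K_\ga(\rho)\ge\Lambda$. Since $K_\ga(\rho)\le(\ka\ell/\rho)^nK_\ga(\ka\ell)$, we have $2C_1\rho_\ga<\ka\ell$. By maximality $K_\ga(2C_1\rho_\ga)<\Lambda$. So Lemma \ref{stab} applies to the tube $\TT_\ga=\TT(\ga,2\rho_\ga)$.

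Go through the dyadic ranges of $\rho_\ga$ in decreasing order, selecting each time a maximal family of tubes disjoint from one another and from those already selected. We obtain countably many curves $\ga_i=(q_i,p_i)$, with radii $\rho_i$ and disjoint tubes $\TT_i$, such that each $\TT_\ga$ meets some $\TT_i$ with $\rho_\ga\le2\rho_i$.

Such an intersection has positive measure. Apply Proposition \ref{smirnov} to a smooth $\theta$ equal to $1$ near $I\times\overline{D'}$. It provides a solution whose graph meets $\TT_\ga\cap\TT_i$ and has no endpoint in $I\times\overline{D'}$. By Lemma \ref{stab}, this solution is defined on all of $I$ and stays close to both $\ga$ and $\ga_i$. Hence
$$\sup_I|q-q_i|\le18\rho_i,\qquad\int_I|p-p_i|\,dt\le24\rho_i .$$
So the graph of $\ga$ spends at least half of the time interval $I$ in the set
$$\{(t,q',p'):\ t\in I,\ |q'-q_i(t)|\le18\rho_i,\ |p'-p_i(t)|\le48\rho_i/\ell\},$$
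whose measure is $C\ell\rho_i^{2n}\ell^{-n}$. By \eqref{comp} and Lemma \ref{fill},
$$\eta(\Gamma)\le CC_\eta\sum_i\rho_i^{2n}\ell^{-n}\le\frac{CC_\eta}\Lambda\sum_i\int_{\TT_i}h\le\frac{CC_\eta}\Lambda\int_{I\times D'_\ka}h\le\frac{CC_\eta\ell\ka}\Lambda\|h\|.\qedhere$$
\end{proof}

The factor $\ell^2$ lets us sum over all dyadic intervals. Define
$$Z_\ka(\ga)=\sum_{I}\log\frac{\ka}{|I|},$$
where $I$ runs over the dyadic intervals which are bad for $\ga$ with speed $\ka$. Each term is at least $1$, because $|I|\le\eps_0\ka$. If the curves of $\eta$ are defined within a time interval of length $T$, there are at most $T/\ell$ relevant intervals of length $\ell$. Consequently, uniformly in $\ka$,
\begin{equation}\label{Z}
\int Z_\ka\,d\eta\le\frac{CC_\eta T}{\eps}\|h\|\sum_{\ell\in2^{\mathbb Z},\ \ell\le\ka}\frac\ell\ka\log\frac\ka\ell\le\frac{CC_\eta T}{\eps}\|h\| .
\end{equation}

\section{Critical points}

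Critical points cannot be discarded: for \eqref{pair}, one is met each time two particles stop approaching each other. We keep the set $D$ of Section 3 and a generalized flow $\eta$. Only interior times of the curves are considered.

\subsection{Typical critical points}
Let $S_\al=D\cap\{u_\al=0\}$. A point $(q,p)\in S_\al$ is \emph{typical} if $A_\al\ne0$, if $u_\be\ne0$ for $\be\ne\al$, and if for every $\be$ the number $v_\be=\phi_\be(q)$ is a Lebesgue point of $V_\be'$:
$$\int_{v_\be-s}^{v_\be+s}|V_\be'(v)-V_\be'(v_\be)|\,dv=o(s).$$
The next lemma replaces the Sard-type lemma of \cite{Hau1}.

\begin{lemma}\label{sard}
For $\eta$-almost every $\ga$ and every $t_0$ with $\ga(t_0)\in S_\al$, the point $\ga(t_0)$ is typical, and $\limsup|u_\al(t)|/|t-t_0|>0$ as $t\to t_0$ from either side.
\end{lemma}

\begin{proof}
By \eqref{comp}, the time spent in $D\cap\{|u_\al|\le s\}$ has $\eta$-integral at most $CC_\eta Ts$. By Fatou's lemma, for almost every $\ga$ this time is $O(s)$ along a sequence $s\to0$. This excludes $u_\al(t)=o(t-t_0)$ on either side of $t_0$.

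Equip $S_\al$ with the measure $d\sigma=dq\,d\mathcal H^{n-1}(p)$. The measure $|A_\al|\,d\sigma$ is finite, and by (H1) it vanishes on the set of non-typical points. Hence this set is contained in a relatively open $O\subset S_\al$ with $\int_O|A_\al|\,d\sigma$ as small as we wish. Let $\pi:D\to S_\al$ be the orthogonal projection of $p$ on $\nu_\al(q)^\perp$, and let $O_s=\pi^{-1}(O)\cap\{|u_\al|\le s\}$. Since $|A_\al-A_\al\circ\pi|\le C|u_\al|$,
$$\frac1s\int_{O_s}|A_\al|\,dz\le C\int_O|A_\al|\,d\sigma+Cs .$$
Suppose that $\ga(t_0)\in O$. By the first part we may assume that $u_\al$ does not vanish identically near $t_0$. Then, for all small $s$, the function $|u_\al|$ goes from $0$ to $s$ while $\ga$ stays in $O_s$. As $\dot u_\al=A_\al$, we get $s^{-1}\int(\mathbf 1_{O_s}|A_\al|)(\ga(t))\,dt\ge1$. By Fatou's lemma and \eqref{comp}, the curves meeting $O$ have measure at most $CC_\eta T\int_O|A_\al|\,d\sigma$.
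\end{proof}

\begin{lemma}\label{simple}
Let a solution start at time $0$ from a typical point of $S_\al$, at which $A_\al=a$. Assume that the $V'_\be(r_\be)$ are integrable and that $\limsup_{t\downarrow0}|u_\al(t)|/t>0$. Then, as $t\downarrow0$,
$$u_\al(t)=at+o(t),\qquad p(t)=p(0)+tF(q(0))+o(t).$$
\end{lemma}

\begin{proof}
Changing the sign of $\phi_\al$ if necessary, we assume $a>0$. Write $r=r_\al-v_\al$ and $u=u_\al$. For $\be\ne\al$ we have $u_\be(0)\ne0$, so
\begin{equation}\label{leb}
\int_0^t|V_\be'(r_\be(s))-V_\be'(v_\be)|\,ds=o(t).
\end{equation}
Therefore
$$\dot u=a+c(t)\cdot\big(V_\al'(r_\al)-V_\al'(v_\al)\big)+E(t),\qquad\int_0^t|E|=o(t),$$
where $c=-|\nu_\al|^2\nabla_{y_\al}\Phi$ is absolutely continuous along the solution. Multiply by $u$ and integrate. The middle term gives $\int_0^tc\cdot\frac d{ds}Y(r(s))\,ds$, where
$$Y(r)=V_\al(v_\al+r)-V_\al(v_\al)-rV_\al'(v_\al)=o(r).$$
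Let $\bar u(t)=\max_{[0,t]}|u|$, so that $|r|\le t\bar u(t)$ on $[0,t]$. After an integration by parts we find $u^2=2ar+o(t\bar u(t))$. This implies first $\bar u(t)=O(t)$, and then
\begin{equation}\label{ener}
u^2=2ar+o(t^2).
\end{equation}

Put $\psi=\sqrt{2r_+/a}$. By the assumption on $u$ and \eqref{ener}, there are $\vartheta\in(0,1/2)$ and $t_k\downarrow0$ with $\psi(t_k)\ge\vartheta t_k$. At times when $\psi\ge\vartheta t$ we have $\dot\psi=u/(a\psi)$, and \eqref{ener} gives $|\dot\psi|=1+o(1)$. Choose $t_*$ so that $|\dot\psi|\ge1/2$ at all such times in $(0,t_*]$, and take $t_k<t_*$. If $\dot\psi(t_k)<0$, the inequalities $\psi\ge\vartheta t$ and $\dot\psi<0$ persist backwards down to $t=0$, which contradicts $\psi(0)=0$. So $\dot\psi(t_k)>0$, and the inequalities $\psi\ge\vartheta t$ and $\dot\psi\ge1/2$ persist on $[t_k,t_*]$. Letting $k\to\infty$, we get $\dot\psi=1+o(1)$ and $u=a\psi\dot\psi=at+o(t)$.

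Now $u\ge at/4$ on $[t/2,t]$ for small $t$. A change of variable shows that the integral of $|V_\al'(r_\al)-V_\al'(v_\al)|$ over this interval is $o(t^2)/t$. Summing over dyadic intervals, we obtain \eqref{leb} for $\be=\al$ too. Hence $\int_0^t|F(q(s))-F(q(0))|\,ds=o(t)$.
\end{proof}

Equations \eqref{ode} and generalized flows are invariant under time reversal. The last two lemmas therefore show that $\eta$-almost every curve is regular.

\subsection{Uniqueness across a critical point}
Two regular solutions leaving the same typical point have velocities which differ by $o(t)$ at time $t$. It is thus enough to show that their distance, suitably measured, is multiplied on average by less than $2$ when $t$ doubles.

\begin{proof}[Proof of Proposition \ref{rigid}]
\textbf{Step 1.} Choice of the curve.

For $j\ge1$ take the splitting in which $\bar V_\al^j$ is a mollification of $V_\al$, with radius tending to $0$ so fast that $\|W^j_\al\|_{W^{1,1}}\le2^{-j}$. At a Lebesgue point $v$ of $V_\al'$,
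\begin{equation}\label{gj}
\lim_{s\to0}\frac1{2s}\int_{v-s}^{v+s}g^j_\al=g_\al^j(v),\qquad\lim_{j\to\infty}g^j_\al(v)=0 .
\end{equation}
Let $\eps$ range over the rationals in $(0,\eps_0]$, denote by $Z_\ka^{j,\eps}$ the corresponding sums, and put
$$\zeta^{j,\eps}=\liminf_{M\to\infty}\frac1M\sum_{k=0}^MZ^{j,\eps}_{2^{-k}} .$$
By \eqref{Z}, \eqref{hnorm} and Fatou's lemma, $\sum_j\int\zeta^{j,\eps}\,d\eta<\infty$. So almost every $\ga$ is regular, satisfies the conclusion of Lemma \ref{sard}, and satisfies
\begin{equation}\label{typ}
Z_\ka^{j,\eps}(\ga)<\infty\ \text{ for all }j,\eps,\ka,\qquad\lim_{j\to\infty}\zeta^{j,\eps}(\ga)=0\ \text{ for all }\eps .
\end{equation}
Fix such a $\ga$, and a regular solution $\tga$ with $\tga(t_0)=\ga(t_0)\in D$. We shall prove that $\tga=\ga$ on a right neighbourhood of $t_0$. This is enough, by time reversal, by connectedness, and because countably many sets $D$ cover $\Omega$.

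\textbf{Step 2.} The point $\ga(t_0)$ is not critical.

Fix any $j$ and $\eps$. On every sufficiently small dyadic interval $I$ with $t_I\le t_0<t_I+\ell$, the curve $\ga$ is transversal, since the $g_\al$ are integrable. Only finitely many speeds occur. By \eqref{typ} one of these intervals is good, and Lemma \ref{stab} with $\rho\to0$ gives $\tga=\ga$ on it.

\textbf{Step 3.} A partition to the right of a critical point.

Assume now that $\ga(t_0)\in S_1$, say, and let $a=A_1(\ga(t_0))\ne0$. Lemma \ref{simple} applies to both curves, so
\begin{equation}\label{apriori}
u_1(t)\sim a(t-t_0),\qquad \tp-p=o(t-t_0),\qquad \xi=o((t-t_0)^2).
\end{equation}
This is the only use of the regularity of $\tga$. If the $V_\al$ are $C^1$, then \eqref{apriori} holds for any solution $\tga$, because $F$ is continuous.

Choose $\delta\in(0,1/2]$ with $\delta\,(2+|F(q(t_0))|)\le\eps_0|a|/4$. We denote by $C_*$ constants which may depend on $a$ and $\delta$, but not on $\eps$ or $j$. The value of $\eps$ will be chosen at the end in terms of $C_*$. Given $\eps$, we use \eqref{gj} and \eqref{typ} to fix $j$ such that
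$$\zeta^{j,\eps}(\ga)<\eps,\qquad g^j_\be(v_\be)\le\eps|a|/64\ \text{ for all }\be,\qquad|F_0-F|(q(t_0))\le1/2,$$
where $v_\be=r_\be(t_0)$. We now drop the indices $j,\eps$.

For a dyadic interval $I=[s,s+\ell]$ with $s>t_0$, put $\tau=s-t_0$, and call $I$ \emph{short} if $\ell\le\delta\tau$. If $\tau$ is small and $I$ is short, then $\ga$ is transversal on $I$, with a speed satisfying
\begin{equation}\label{speed}
|a|\tau/4\le\ka\le2|a|\tau .
\end{equation}
Indeed, $\min_\be\ka_\be=\ka_1\sim|a|\tau$. Condition (T1) follows from the choice of $\delta$ and the continuity of $F_0$. For every $\be$, including $\be=1$, the interval $J_\be$ lies within distance $4\ka_\be\tau$ of $v_\be$. So \eqref{gj} gives
$$\int_{J_\be}g_\be\le8\ka_\be\tau\,(g_\be(v_\be)+o(1))\le\eps\ka\ka_\be,$$
which is (T2).

The maximal short intervals tile $(t_0,\infty)$, and they satisfy $\delta\tau/4\le\ell\le\delta\tau$. We call them \emph{principal}. Let $t_1$ be an endpoint of one of them, so close to $t_0$ that the above holds before $t_1$, with $\ka\le1$. Bisect each bad principal interval in $(t_0,t_1]$, then each bad half, and so on. All the resulting intervals are short. By \eqref{speed} and \eqref{typ}, each principal interval contains only finitely many bad dyadic intervals. We thus obtain a locally finite partition of $(t_0,t_1]$ into good intervals, each of which is either principal or one half of a bad interval.

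\textbf{Step 4.} Growth of the distance.

If $t_1$ is close enough to $t_0$, then by \eqref{apriori} the curve $\tga$ is near $\ga$ on each principal interval, and $|\tp-p|\le\ka/4$ on each short interval. Formula \eqref{defw} does not involve the interval, so it defines a continuous function $w$ on $(t_0,t_1]$. Set
$$\Theta(t)=\max\Big(\frac{|\xi(t)|}{t-t_0},\,|w(t)|\Big).$$
By \eqref{apriori}, \eqref{mu} and \eqref{speed}, after moving $t_1$ closer to $t_0$ once more,
\begin{equation}\label{Theta}
\Theta(t)\le C_*\eps\,(t-t_0).
\end{equation}
We claim that on each interval $I=[s,s+\ell]$ of the partition
\begin{equation}\label{growth}
\sup_I\Theta\le\Big(1+C_*\eps\,\frac\tau\ell\Big)\Theta(s).
\end{equation}
If $2C_1\tau\Theta(s)<\ka\ell$, we apply Lemma \ref{stab} with $\rho\downarrow2\tau\Theta(s)$. Since $|\xi(s)+(t-s)w(s)|\le(t-t_0)\Theta(s)$, inequality \eqref{affine} gives \eqref{growth}. Otherwise $\Theta(s)\ge|a|\ell/(8C_1)$, and \eqref{growth} follows from \eqref{Theta}.

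For a principal interval, the factor in \eqref{growth} is at most $e^{C_*\eps}$. For one half of a bad interval $I'$ with speed $\ka'$, it is at most $(\ka'/|I'|)^{C_*}$, by \eqref{speed} and because $\ka'/|I'|\ge1/\eps_0$.

For large $M$, choose an endpoint $s_M$ of a principal interval with $4\le2^M|a|(s_M-t_0)\le8$. There are at most $C_*M$ principal intervals in $[s_M,t_1]$, and all the speeds there lie in $[2^{-M},1]$. Multiplying the inequalities \eqref{growth}, and using \eqref{Theta} at time $s_M$, we obtain
$$\sup_{[s_M,t_1]}\Theta\le C_*2^{-M}\exp\Big(C_*\eps M+C_*\sum_{k=0}^MZ_{2^{-k}}(\ga)\Big).$$
Since $\zeta(\ga)<\eps$, the right hand side is at most $C_*2^{-M}e^{2C_*\eps M}$ for infinitely many $M$. We choose $\eps$ so that $2C_*\eps<\log2$. Then $\Theta=0$ on $(t_0,t_1]$, and $\tga=\ga$ on this interval.
\end{proof}

\section{The flow and the transport equation}

\begin{proof}[Proof of Theorem \ref{thloc}]
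\textbf{Step 1.} The orbits.

Define an orbit to be a regular and rigid solution on an open interval which, near each finite end of this interval, is not contained in a compact subset of $\Omega$. Let $\Omega_*$ be the union of the images of all orbits. Time translates of orbits are orbits. A regular solution which agrees with an orbit at one time is a restriction of it, since the orbit has no continuous extension to a finite end. If the $V_\al$ are $C^1$, this is true of any solution. We thus have i, ii and the group property, provided $\Omega_*$ has full measure.

Let $\Omega_k$ be relatively compact open sets increasing to $\Omega$, and let $P_k=(-k,k)\times\Omega_k$. Apply Propositions \ref{smirnov} and \ref{rigid} with a smooth $\theta$ equal to $1$ on $P_k$. We find that almost every point of $P_k$ lies on the graph of a regular and rigid solution whose two endpoints are outside $P_k$. (The union of the graphs of a Borel set of curves is analytic, hence measurable.) So almost every $(t,z)$ has this property for all large $k$. By rigidity, the corresponding solutions agree with one another, and their union is an orbit. Hence $\Omega_*$ has full measure.

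Almost every curve of a generalized flow meets $\Omega_*$ at an interior time, by \eqref{comp}, and is regular, by Proposition \ref{rigid}. It is therefore an arc of an orbit. This includes its endpoints, since its image is compact.

\textbf{Step 2.} Transport of bounded solutions.

Let $f$ be a solution with $0\le f\le1$. We use its weakly-$*$ continuous representative in time, for which $f(0)=f^o$. Let $0\le s<t$, and let $\chi\in C^\infty_c(\Omega)$ be nonnegative and equal to $1$ on $\Omega_k$. We apply Proposition \ref{smirnov} to $\theta=\mathbf 1_{[s,t]}\chi f$, for which
$$\mathfrak m=\delta_s\otimes\chi f(s)-\delta_t\otimes\chi f(t)+\mathbf 1_{[s,t]}f\,b\cdot\nabla\chi .$$
The last term vanishes on $\Omega_k$. Let $E_k$ be the set of $z\in\Omega_*$ whose orbit is defined and stays in $\Omega_k$ during $[0,t-s]$. By Step 1, three properties are equivalent for almost every curve: to start in $\{s\}\times E_k$, to end in $\{t\}\times X_{t-s}(E_k)$, and to be defined on $[s,t]$ with values in $\Omega_k$. The curves with these properties are determined by either endpoint. Taking $f=1$, we see from the Lusin--Souslin theorem that $E_k$, its image, $X_{t-s}$ and its inverse are measurable. For any $f$ as above and any bounded Borel $\varphi$, we get
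$$\int_{E_k}\varphi(X_{t-s}(z))\,f(s,z)\,dz=\int_{X_{t-s}(E_k)}\varphi(z)\,f(t,z)\,dz .$$
The case $f=1$, with $k\to\infty$, shows that the flow preserves Lebesgue measure. This completes iii. The general case then gives
\begin{equation}\label{const}
f(t,X_{t-s}(z))=f(s,z)\qquad\text{for a.e. }z\text{ with }T_+(z)>t-s .
\end{equation}
Constants are solutions, so \eqref{const} extends to all bounded solutions.

\textbf{Step 3.} Renormalization.

Let $\varphi$ be a test function supported in $[0,T)\times\Omega_k$, and let $\eta$ be given by Proposition \ref{smirnov} for $\theta=\mathbf 1_{[0,T]}\chi$. Under $\eta$, the law of $\ga(s)$ is absolutely continuous for $s=0$ and for almost every $s$. By \eqref{const} and Fubini's theorem, for almost every $\ga$ the function $f(t,\ga(t))$ is a.e.\ equal to a constant $c_\ga$, and $c_\ga=f^o(\ga(0))$ if $t_\ga^-=0$. Endpoints at positive times lie outside the support of $\varphi$. Hence
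\begin{equation}\label{renorm}
\int\omega(f)(\partial_t\varphi+b\cdot\nabla\varphi)=\int\omega(c_\ga)\Big[\varphi(t,\ga(t))\Big]_{t_\ga^-}^{t_\ga^+}d\eta=-\int\omega(f^o)\varphi(0,\cdot),
\end{equation}
which proves iv.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thglob}]
\textbf{Step 1.} Almost all orbits are global.

By conservation of energy, $|\dot q|\le C_z(1+|q|)$ along the orbit of $z$. If $T_+(z)<\infty$, then $p$ is bounded on $[0,T_+)$ and $q$ has a limit at $T_+$. This limit is not in $Q$, by Theorem \ref{thloc}.i. Since $U$ is bounded above along the orbit, it belongs to $\Sigma$.

Fix $T,R\geq1$, and consider the data with $1/T\le T_+\le T$ and $|p|\le R$ on $[0,T_+)$. Cover $\Sigma$ by balls $B(q_i,\rho_i)$ with $\rho_i\le R/T$ and $\sum\rho_i^{n-1}$ arbitrarily small. An orbit ending in $B(q_i,\rho_i)$ spends a time at least $\rho_i/R$ in $B(q_i,2\rho_i)\times \overline B(0,R)$. As the flow preserves measure, the corresponding data have measure at most $CTR^{n+1}\rho_i^{n-1}$. Summing over $i$ shows that $T_+=\infty$ a.e. The same argument applies to $T_-$.

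\textbf{Step 2.} The Cauchy problem.

By \eqref{const}, a bounded solution must be $f^o\circ X_{-t}$. Applying this to $\arctan f$, we obtain the same for a renormalized solution. Conversely, $f^o\circ X_{-t}$ is constant along orbits, so it satisfies \eqref{renorm}.

\textbf{Step 3.} Stability.

Let $\varphi\in C_c(\Omega)$. The functions $f_k(t)=\varphi\circ X^k_{-t}$ are uniformly bounded, and equicontinuous in time with values in $\mathcal D'(\Omega)$. Each weak limit solves \eqref{liou} with datum $\varphi$. Hence $f_k(t)$ converges weakly to $\varphi\circ X_{-t}$ for every $t\ge0$, and for $t\le0$ by time reversal. Since $\|f_k(t)\|_{L^2(\Omega)}\le\|\varphi\|_{L^2}=\|\varphi\circ X_{-t}\|_{L^2}$, the convergence is strong in $L^2(\Omega)$. Let $\varphi$ range over a countable family of bump functions subordinate to a base of the topology of $\Omega$. Then every subsequence of $X^k_{-t}$ has a further subsequence which converges a.e.\ to $X_{-t}$.
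\end{proof}

\section{The case of $N$ particles}

We return to particles of masses $\mathsf m_i>0$ and positions $x_i\in\RR^d$, which obey
\begin{equation}\label{Nbody}
\mathsf m_i\ddot x_i=-\sum_{j\ne i}V_{ij}'(|x_i-x_j|)\,\frac{x_i-x_j}{|x_i-x_j|},\qquad V_{ij}=V_{ji}.
\end{equation}
In the variables $q_i=\sqrt{\mathsf m_i}\,x_i$ this is \eqref{ode}--\eqref{pair}, with $n=Nd$ and $Q=\{x_i\ne x_j\text{ for }i\ne j\}$.

\begin{thm}\label{thN}
Let $N\ge2$ and $d\ge1$ be arbitrary, and let $V_{ij}'\in L^1_{loc}(0,\infty)$.
\begin{itemize}
\item[i.] The conclusions of Theorem \ref{thloc} hold for \eqref{Nbody}. In particular the maximal a.e.\ flow exists and is unique, and bounded solutions of the Liouville equation are renormalized. If the $V_{ij}'$ are continuous, almost every initial condition has a unique maximal classical solution.
\item[ii.] Assume that $V_{ij}(r)\ge-C(1+r^2)$, and that either $d\ge2$ or all the $V_{ij}(r)$ tend to $+\infty$ as $r\to0$. Then the conclusions of Theorem \ref{thglob} hold: the flow is global and stable, and the Liouville equation has a unique renormalized solution for every measurable datum.
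\item[iii.] For $d=1$, the conclusions of both theorems also hold on $Q=\RR^N$ for $U=\sum_{i<j}V_{ij}(x_i-x_j)$, when $V_{ij}'\in L^1_{loc}(\RR)$ and $V_{ij}(r)\ge-C(1+r^2)$.
\end{itemize}
\end{thm}

\begin{proof}
Take $\phi_{ij}=|x_i-x_j|$, or $\phi_{ij}=x_i-x_j$ in case iii, and let $\Phi$ be the sum. Among the $N$ blocks of $\nabla\phi_{ij}$, exactly those of index $i$ and $j$ are nonzero. So (H1) holds. If $d\ge2$, the set $\partial Q$ is a finite union of subspaces of codimension $d$, and $\mathcal H^{n-1}(\partial Q)=0$. In the other cases of ii and iii, $\Sigma$ is empty.
\end{proof}

\textbf{Remarks}
\begin{itemize}
\item[i.] Every bounded measurable central force satisfies the lower bound on the potential. For such forces in $\RR^d$, the deterministic particle system of \cite{JW} therefore has a unique global a.e.\ flow.
\item[ii.] Theorem \ref{thloc} also covers many-body potentials such as $\sum_iP\big(\sum_{j\ne i}V(|x_i-x_j|)\big)$ with $P\in C^2$. With vector-valued $V_\al$, it covers non-central pair potentials given by finite sums $\sum_kV_k(|x|)Y_k(x/|x|)$ with $Y_k\in C^2$. In both cases the radial functions need only be locally absolutely continuous.
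\end{itemize}

\end{document}
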